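\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\def\R{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\ee{\varepsilon}
\def\rd{{\rm d}}
\def\rD{{\rm D}}
\def\re{{\rm e}}
\def\ri{{\rm i}}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\myStep}[2]{\medskip\noindent{\bf Step #1} --- #2\\}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Complete hyperbolicity for any number of soft spheres
with a repulsive step potential.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $N \ge 2$ particles on a flat torus of dimension $d \ge 2$, interacting through a repulsive piecewise-constant pair potential, form a completely hyperbolic system. That is, almost everywhere the only zero Lyapunov exponents are those forced by conservation of energy and momentum. This holds for all masses, at every density, and on every energy surface, and it includes the penetrable-sphere and square-shoulder gases. For bounded potentials, earlier results of this type were limited to two particles. It follows that the ergodic components have positive measure. The main step is to show that a one-form attached to the neutral perturbations of an orbit satisfies an integrability condition. Repulsion is necessary, as one attractive step already destroys complete hyperbolicity for two particles. For bounded repulsive step potentials we also show that the Kolmogorov--Sinai entropy per particle stays bounded away from zero as $N \to \infty$, at every density and temperature.
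\end{abstract}

\section{Introduction}
\label{sec:intro}

The instability of molecular collisions is the usual dynamical explanation for the statistical behaviour of a gas. For hard spheres on a torus this explanation has been made rigorous through the programme begun by Sinai \cite{Si70,SiCh87}. Sim\'anyi and Sz\'asz \cite{SiSz99} proved that, for almost all masses and radii, such systems are {\em completely hyperbolic}, meaning that all relevant Lyapunov exponents are nonzero almost everywhere. Sim\'anyi then removed the restriction on the parameters \cite{Si02}, and later completed the proof of ergodicity \cite{Si13}.

Much less is known when the spheres are soft, so that the pair potential takes finite nonzero values. Two particles are equivalent to one particle in a periodic potential. Here hyperbolicity has been established for various potentials, including a single step, in the plane \cite{Ku76,Ba88,DoLi91,Ma92} (see also \cite{ChCo22}), and by B\'alint and T\'oth \cite{BaTo06} for a class of potentials in higher dimensions. There are also hyperbolic systems of many particles on a line that combine hard collisions with linear potentials \cite{Wo98}. In the other direction, smooth potentials can produce stable motions, both for two particles \cite{Do99} and for many \cite{RoTu22}. This leaves a basic question: is there a soft pair potential whose $N$-particle gas is completely hyperbolic for every $N$? To our knowledge no bounded potential was known to have this property even for $N = 3$.

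In this paper we answer the question by showing that {\em every} repulsive step potential has this property, with no condition on the masses, the density, or the energy. Hard spheres are a special case, so the result contains the hard-sphere theorem of \cite{Si02}, which we do not use. We do not prove ergodicity.

We use the method of invariant cones \cite{Wo85,LiWo95}. Let $\xi$ and $\eta$ be infinitesimal perturbations of the positions and velocities. For a repulsive step potential the quantity
\begin{equation}
Q(\xi,\eta) = \ip{\xi}{\eta}
\label{eq:Q}
\end{equation}
never decreases, so the cone $Q \ge 0$ is invariant. With $N \ge 3$ no single collision increases $Q$ strictly for all perturbations transverse to the flow, so strict growth has to come from finite blocks of collisions. The obstruction is the {\em neutral space} \cite{KrSi90}, which consists of the perturbations that leave all velocities unchanged. In \cite{Si02} this space is analysed by using the fact that velocities and neutral vectors are propagated by orthogonal reflections. A soft collision has no such description. The deflection depends on the speed, and a neutral vector can be stretched or compressed by an arbitrarily large factor.

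We instead attach to a field $w$ of neutral vectors the one-form $\theta = \ip{w}{\rd v}$, and represent $\rd \theta$ by a linear operator. The conservation laws of individual collisions make this operator nilpotent, while the monotonicity of $Q$ over a long block makes it symmetric. Therefore it is zero. One Lie bracket then shows that two pairs of particles with a common member are advanced in time by the same amount, and from this it follows that the only neutral direction is that of the flow.

We define the model and state the results in \S\ref{sec:results}. In \S\ref{sec:collisions} we differentiate the collision rule, obtain the invariant cone, and show that no group of particles can avoid the others. The integrability condition for $\theta$ is derived in \S\ref{sec:neutral} and used in \S\ref{sec:exponents} to prove complete hyperbolicity. The entropy is estimated in \S\ref{sec:entropy}, and \S\ref{sec:conc} describes what remains open. Appendix \ref{app:KS} checks the regularity conditions needed for Pesin theory.

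\section{Chaos in gases of soft spheres}
\label{sec:results}

Let $d \ge 2$ and let $\Gamma \subset \R^d$ be a lattice of full rank. We consider $N \ge 2$ particles on $\R^d/\Gamma$ with masses $m_i > 0$, positions $q_i$, and velocities $v_i$.

\begin{definition}
A {\em step potential} is a function
\begin{equation}
\varphi(r) = \sum_{k \,:\, r < r_k} u_k \,, \qquad r \ge 0,
\nonumber
\end{equation}
where $0 < r_1 < \cdots < r_p$, with $p \ge 1$, and $u_1,\ldots,u_p$ are nonzero real numbers, except that $u_1 = +\infty$ is allowed. It is {\em repulsive} if $u_k > 0$ for all $k$.
\end{definition}

With $p = 1$ a repulsive step potential describes hard spheres if $u_1 = \infty$, and penetrable spheres \cite{LiWa98} if $u_1 < \infty$. With $p = 2$ and $u_1 = \infty$ it describes the square-shoulder gas. Given a step potential $\varphi_{ij}$ for each pair of particles, the potential energy is
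\begin{equation}
U(q) = \sum_{i<j} \sum_{\gamma \in \Gamma} \varphi_{ij} \big( |q_i - q_j - \gamma| \big).
\nonumber
\end{equation}
Any number of particles may overlap, and the range of the potential need not be small compared with the torus. The particles move freely until a pair reaches a step. The pair crosses the step if it has enough energy to do so and is reflected otherwise, see \S\ref{sub:rule}. We call either event a {\em collision}.

As usual we set the total momentum to zero and identify configurations that differ by a common translation. Velocities then belong to
\begin{equation}
V = \Big\{ v \in (\R^d)^N \,\Big|\, \sum_i m_i v_i = 0 \Big\},
\qquad \ip{v}{v'} = \sum_i m_i \, v_i \cdot v_i' \,.
\nonumber
\end{equation}
This is a Euclidean space of dimension $D = d(N-1)$, and we write $\| \cdot \|$ for its norm. Configurations belong to a flat torus $\bT$, the quotient of $V$ by the orthogonal projection of $\Gamma^N$. The function $U$ takes finitely many values on $\bT$ and is locally constant off finitely many hypersurfaces, which we call {\em walls}.

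An energy $E \in \R$ is {\em admissible} if $\{ U < E \}$ has positive volume. The energy surface is
\begin{equation}
X_E = \left\{ (q,v) \in \bT \times V \,\middle|\,
q \text{ is on no wall},~ v \ne 0,~ \tfrac{1}{2} \| v \|^2 + U(q) = E \right\}.
\nonumber
\end{equation}
Its Liouville probability measure $\mu_E$ is proportional to $\| v \|^{D-2} \,\rd q \,\rd \sigma$, where $\sigma$ is the uniform measure on the direction of $v$. The flow $\Phi^t$ is defined almost everywhere and preserves $\mu_E$, see \S\ref{sub:return}.

The tangent space at $x = (q,v)$ is $\cT_x = \{ (\xi,\eta) \in V \times V \,|\, \eta \perp v \}$, and it contains the flow direction $F = (v,0)$. We identify $\hat{\cT}_x = \cT_x / \R F$ with $v^\perp \times v^\perp$ and give it the product norm.

\begin{definition}
The flow is {\em completely hyperbolic} on $X_E$ if, for $\mu_E$-almost every $x$, we have $\hat{\cT}_x = E^s \oplus E^u$, where both subspaces have dimension $D-1$, and under $\rD \Phi^t$ vectors in $E^s$ [resp.~$E^u$] decay exponentially as $t \to \infty$ [resp.~$t \to -\infty$].
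\end{definition}

\begin{theorem}
Let $d \ge 2$ and $N \ge 2$, let the lattice and the masses be arbitrary, and suppose each $\varphi_{ij}$ is a repulsive step potential. Then for every admissible $E$ the flow is completely hyperbolic on $X_E$. Moreover, up to a null set $X_E$ is a finite or countable union of ergodic components of positive measure, and the flow has positive entropy on each of them.
\label{th:main}
\end{theorem}

The assumption of repulsion cannot be dropped.

\begin{proposition}
Let $\varphi$ be a step potential that is not repulsive. If $N = 2$ and all nonzero vectors of $\Gamma$ are longer than $2 r_p$, then for all sufficiently large $E$ the flow is not completely hyperbolic on $X_E$.
\label{pr:converse}
\end{proposition}

Thus a step potential gives complete hyperbolicity for all $N$, $\Gamma$, and $E$ if and only if it is repulsive. Our last result shows that the instability survives in the thermodynamic limit. Let $\mu_\beta$ denote the Gibbs probability measure on $\bT \times V$, whose density is proportional to $\exp \big( {-\beta} \big( \frac{1}{2} \| v \|^2 + U(q) \big) \big)$.

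\begin{theorem}
Let $d \ge 2$, let $\varphi$ be a bounded repulsive step potential, and let $\rho, \beta > 0$. Consider $N$ particles of unit mass with $\varphi_{ij} = \varphi$ and $\Gamma = L \mathbb{Z}^d$, where $N = \rho L^d$. There exists $c > 0$, independent of $N$, such that the Kolmogorov--Sinai entropy satisfies $h(\Phi^1,\mu_\beta) \ge c N$ for all sufficiently large $N$.
\label{th:entropy}
\end{theorem}

\section{Collisions and an invariant cone}
\label{sec:collisions}

This section collects the properties of individual collisions and constructs the flow. Except in \S\ref{sub:converse}, all potentials are from now on assumed to be repulsive.

\subsection{Walls and the collision rule}
\label{sub:rule}

For $i \ne j$ let $m_{ij} = \frac{m_i m_j}{m_i + m_j}$ and define $P_{ij} : V \to V$ by
\begin{equation}
(P_{ij} v)_i = \frac{m_{ij}}{m_i} (v_i - v_j), \qquad
(P_{ij} v)_j = \frac{m_{ij}}{m_j} (v_j - v_i),
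\label{eq:P}
\end{equation}
with all other components zero. This is an orthogonal projection of rank $d$, and $\| P_{ij} v \|^2 = m_{ij} |v_i - v_j|^2$. When lifted to $V$, each wall is a cylinder $\| P(q - q^*) \| = R$, where $P = P_{ij}$ and $R = \sqrt{m_{ij}} \,r_k$. Its outward unit normal is $n = \frac{1}{R} P(q - q^*)$. Two distinct cylinders meet in a set of dimension at most $D-2$.

Suppose an orbit reaches a point on exactly one wall with velocity $v^-$. Let $a^- = \ip{v^-}{n}$ and let $\delta U$ be the change in $U$ that would result from crossing the wall. Thus $\delta U = u_k$ on entering the cylinder and $\delta U = -u_k$ on leaving it. The collision is {\em regular} if $a^- \ne 0$ and $(a^-)^2 \ne 2 \,\delta U$. In this case the outgoing velocity is
\begin{equation}
v^+ = v^- + (a^+ - a^-) n, \qquad
a^+ = \begin{cases}
{\rm sgn}(a^-) \sqrt{(a^-)^2 - 2 \,\delta U}, & (a^-)^2 > 2 \,\delta U, \\
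-a^-, & (a^-)^2 < 2 \,\delta U.
\end{cases}
\label{eq:rule}
\end{equation}
We need two features of \eqref{eq:rule}. First, $(a^+)^2 - (a^-)^2$ is locally constant. Since $P n = n$, this gives
\begin{equation}
(I - P) v^+ = (I - P) v^-, \qquad
\| P v^+ \|^2 - \| P v^- \|^2 \text{ is locally constant}.
\label{eq:conservation}
\end{equation}
Second, whether the orbit enters, leaves, or is reflected, repulsion implies
\begin{equation}
\Delta = a^+ - a^- > 0.
\label{eq:Delta}
\end{equation}

\subsection{The derivative of a collision}

Over a free motion of duration $s$ a tangent vector evolves by $(\xi,\eta) \mapsto (\xi + s \eta, \eta)$. For a regular collision define linear maps on $V$ by
\begin{equation}
M \xi = \xi + \frac{\Delta}{a^-} \ip{\xi}{n} n, \qquad
\Pi \xi = \xi - \frac{\ip{\xi}{n}}{a^+} v^+, \qquad
K = \frac{\Delta}{R} \,\Pi^{\sf T} P \,\Pi.
\nonumber
\end{equation}
The map $M$ is symmetric. It fixes $n^\perp$ pointwise and multiplies $n$ by $a^+/a^-$.

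\begin{lemma}
At a regular collision tangent vectors are transformed by
\begin{equation}
\xi^+ = M \xi^-, \qquad \eta^+ = M^{-1} \eta^- + K \xi^+.
\label{eq:derivative}
\end{equation}
The map $K$ is positive semi-definite, satisfies $K = P K P$, and has an eigenvalue at least $\Delta/R$. Also $K \xi^+ = 0$ if and only if $P \xi^- = \alpha P v^-$ for some $\alpha \in \R$, and in this case
\begin{equation}
\xi^+ - \alpha v^+ = \xi^- - \alpha v^-.
\label{eq:advance}
\end{equation}
\label{le:derivative}
\end{lemma}

\begin{proof}
The variation of the collision time is $\delta t = -\ip{\xi^-}{n} / a^-$, and the variation of the collision point is
\begin{equation}
y = \xi^- + \delta t \,v^- = \xi^+ + \delta t \,v^+ \in n^\perp.
\label{eq:y}
\end{equation}
Hence $\xi^+ = M \xi^-$ and $y = \Pi \xi^+$. The variation of the normal is $\delta n = P y / R$. It is orthogonal to $n$, so $\delta a^- = \ip{\eta^-}{n} + \ip{v^+}{\delta n}$. Since $a^+ \delta a^+ = a^- \delta a^-$, differentiating \eqref{eq:rule} gives
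\begin{equation}
\eta^+ = \eta^- - \frac{\Delta}{a^+} \,\delta a^- n + \Delta \,\delta n
= M^{-1} \eta^- + \Delta \,\Pi^{\sf T} \delta n,
\nonumber
\end{equation}
which is \eqref{eq:derivative}.

We have $\ip{\xi}{K \xi} = \frac{\Delta}{R} \| P \Pi \xi \|^2 \ge 0$ by \eqref{eq:Delta}, and $P \Pi = P \Pi P$ gives $K = P K P$. As $d \ge 2$ there is a unit vector $\xi \perp n$ with $P \xi = \xi$, and it satisfies $\ip{\xi}{K \xi} = \Delta/R$.

Finally, $K \xi^+ = 0$ if and only if $P y = 0$. If $P y = 0$ then $P \xi^- = \alpha P v^-$ with $\alpha = -\delta t$. Conversely, if $P \xi^- = \alpha P v^-$, then taking the inner product with $n$ shows $\alpha = -\delta t$, so $P y = 0$. Equation \eqref{eq:advance} is then \eqref{eq:y}.
\end{proof}

As for hard spheres, we call $\alpha$ the {\em advance} of the collision. Since $M$ and $K$ are symmetric, both free motions and collisions preserve the form
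\begin{equation}
\omega \big( (\xi,\eta), (\xi',\eta') \big) = \ip{\xi}{\eta'} - \ip{\xi'}{\eta}.
\nonumber
\end{equation}
They also map $F$ to $F$. Both $\omega$ and the form $Q$ of \eqref{eq:Q} are well-defined on $\hat{\cT}_x$, where $Q$ has signature $(D-1,D-1)$.

\begin{lemma}
Follow a tangent vector along an orbit segment whose collisions are regular, between two times $t_0 < t_1$ that are not collision times. Then $Q(t_1) \ge Q(t_0)$, with equality if and only if $\eta = 0$ throughout $[t_0,t_1]$.
\label{le:monotone}
\end{lemma}

\begin{proof}
By \eqref{eq:derivative},
\begin{equation}
Q(t_1) - Q(t_0) = \int_{t_0}^{t_1} \| \eta \|^2 \,\rd t + \sum_{\rm collisions} \ip{\xi^+}{K \xi^+}.
\nonumber
\end{equation}
Every term is non-negative, so equality forces $\eta = 0$. Conversely $\eta = 0$ implies $Q = 0$.
\end{proof}

\subsection{The return map}
\label{sub:return}

Fix an admissible $E$. We regard the faces of a fundamental parallelepiped of $\bT$ as {\em auxiliary walls}. Orbits cross these unchanged, so $M = I$ and $K = 0$, and the crossings are not counted as collisions. Let $\Sigma$ be the set of incoming states $(q,v^-)$ of energy $E$ for which $q$ is on exactly one wall, true or auxiliary, and the event is a regular collision or a transverse crossing. Let $f$ be the map taking each event to the next, and $\tau > 0$ the time between them. The speed takes finitely many positive values, so $\tau$ is bounded.

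The states whose next or previous event is tangential, lies on two walls, or has $(a^-)^2 = 2 \,\delta U$ form a semi-algebraic set of lower dimension. Thus $f$ is defined and invertible almost everywhere. It preserves $\omega$, and hence the associated volume $|a^-| \, \| v^- \|^{D-2} \,\rd q \,\rd \sigma$, where $\rd q$ is now area on the walls. This volume is finite, and we normalise it to a probability measure $\nu$. By Poincar\'e recurrence the sum of $\tau$ along almost every orbit diverges in both directions. So almost every orbit is {\em regular}: it exists for all time, its collisions are regular, and they do not accumulate. The flow $(\Phi^t,\mu_E)$ is the suspension of $(f,\nu)$ with roof function $\tau$.

We view $\rD f$ as acting between the spaces $\hat{\cT}_x$. By \eqref{eq:derivative} its norm and the norm of its inverse are at most a constant times $|a^- a^+|^{-2}$. Also $(a^+)^2$ is either $(a^-)^2$ or $(a^-)^2 \pm 2 u_k$, so $\ln |a^-|$ and $\ln |a^+|$ are $\nu$-integrable. Therefore Oseledets' theorem applies to $\rD f$.

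\subsection{Groups of particles cannot avoid one another}

The next result is a weak ball-avoiding theorem in the sense of \cite{Sz00}.

\begin{lemma}
Let $C$ be a nonempty proper subset of $\{ 1,\ldots,N \}$. Almost every orbit has collisions between a particle in $C$ and a particle not in $C$ at arbitrarily large positive and negative times.
\label{le:avoid}
\end{lemma}

\begin{proof}
By invariance of $\mu_E$ and time reversal, it is enough to show that the regular orbits with no such collision for $t > 0$ form a null set. Suppose they do not.

Let $b \in \R^d$ be the velocity of the centre of mass of $C$ minus that of its complement. We can rotate $b$ while fixing $q$ and all relative velocities within each group. This acts orthogonally on $V$, so preserves $\mu_E$. By Fubini's theorem we may fix $q$, these relative velocities, and $|b| > 0$, so that the two groups never collide for all $e = b/|b|$ in a set $\Theta \subset S^{d-1}$ of positive measure.

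For these orbits each group moves independently of the other, and changing $e$ only adds a constant velocity to each group. Choose $i \in C$ and $j \notin C$. After lifting to $\R^d$ we have
\begin{equation}
q_i(t) - q_j(t) = \zeta(t) + t |b| e, \qquad e \in \Theta,
\label{eq:boost}
\end{equation}
where $\zeta$ does not depend on $e$. Let $r$ be the radius of a step of $\varphi_{ij}$, and let $\chi(z)$ be the number of $\gamma \in \Gamma$ with $|z - \gamma| < r$. Particles $i$ and $j$ never collide, so $\chi$ takes the value $\chi(\zeta(0))$ at all points \eqref{eq:boost}. But $\chi$ jumps by one across a generic point of the sphere $|z| = r$. Hence the points \eqref{eq:boost} avoid a nonempty open subset of $\R^d/\Gamma$.

On the other hand, let $k \ne 0$ belong to the dual lattice. As $d \ge 2$, the distribution of $k \cdot e$ for $e \in \Theta$ is absolutely continuous. By the Riemann--Lebesgue lemma
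\begin{equation}
\int_\Theta \re^{2 \pi \ri k \cdot (\zeta(t) + t |b| e)} \,\rd e \to 0, \qquad \text{as } t \to \infty.
\nonumber
\end{equation}
So the points \eqref{eq:boost} become equidistributed in $\R^d/\Gamma$, a contradiction.
\end{proof}

\section{An integrability condition for the neutral space}
\label{sec:neutral}

In \S\ref{sub:settled} we show that the neutral space is almost always determined by a finite piece of the past, and also by a finite piece of the future. In \S\ref{sub:theta} we compare these two descriptions.

\subsection{Neutral vectors and settled points}
\label{sub:settled}

Let $x \in X_E$ have a regular orbit with infinitely many collisions in both directions of time. The collisions divide the orbit into {\em flights}, which we index by $k \in \mathbb{Z}$ so that flight $0$ contains $x$. The velocity $v^{(k)}$ on flight $k$ is an analytic function of the initial point near $x$. Define
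\begin{equation}
H_k = \ker \rd v^{(k)} \subset \cT_x \,, \qquad
\cN_{k,k'} = \bigcap_{k \le j \le k'} H_j \,, \qquad
\cN = \cN_{-\infty,\infty} \,.
\nonumber
\end{equation}
The space $H_k$ consists of the vectors that have $\eta = 0$ on flight $k$. It has dimension $D$ and $\omega$ vanishes on it. Since $Q = 0$ whenever $\eta = 0$, Lemma \ref{le:monotone} gives
\begin{equation}
\cN_{k,k'} = H_k \cap H_{k'}
\label{eq:twoEnds}
\end{equation}
for finite $k \le k'$. We call $\cN$ the {\em neutral space} and write $\cN = W \times \{ 0 \}$. Then $W = W(x)$ is a subspace of $V$ containing $v$.

\begin{definition}
Let $\ell \ge 1$. The point $x$ is {\em $\ell$-settled} if $\cN_{-\ell,0} = \cN_{0,\ell} = \cN$ at $x$, and the dimension of $\cN_{-\ell,\ell}$ is constant in a neighbourhood of $x$.
\end{definition}

\begin{lemma}
Almost every $x \in X_E$ is $\ell$-settled for some $\ell$.
\label{le:settled}
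\end{lemma}

\begin{proof}
The dimension of $\cN_{0,\infty}$ at $\Phi^t(x)$ is non-decreasing in $t$, and its integral over $x$ does not depend on $t$. So for almost every $x$ it is the same for all integers $t$. The nested spaces $\cN_{k,\infty}$ at $x$ are then all equal, and hence equal to $\cN$. In the same way $\cN_{-\infty,0} = \cN$. A decreasing sequence of subspaces is eventually constant, so $\cN_{-\ell,0} = \cN_{0,\ell} = \cN$ for all large $\ell$.

For each $\ell$, the points whose orbits are regular from flight $-\ell$ to flight $\ell$ form an open set. On each of its connected components the matrix $\big( \rd v^{(k)} \big)_{|k| \le \ell}$ is analytic, so has locally constant rank outside a null set.
\end{proof}

\subsection{The one-form of a neutral field}
\label{sub:theta}

Near an $\ell$-settled point the spaces $\cN_{-\ell,\ell}$ form an analytic vector bundle. To an analytic section $Z = (w,0)$ of this bundle we attach the one-form
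\begin{equation}
\theta = \omega(Z,\cdot\,) = \ip{w}{\rd v}.
\nonumber
\end{equation}
The skew-orthogonal complement of $\cN$ in $\cT_x$ is $\cN^\omega = V \times W^\perp$.

\begin{proposition}
Let $x$ be $\ell$-settled and let $Z$ be an analytic section of $\cN_{-\ell,\ell}$ near $x$. Then, at $x$,
\begin{equation}
\rd \theta(Y,Y') = 0, \qquad \text{for all } Y, Y' \in \cN^\omega.
\nonumber
\end{equation}
\label{pr:closed}
\end{proposition}

\begin{proof}~

\myStep{1}{The form $\rd \theta$ vanishes on $H_k + H_{k+1}$ for $-\ell \le k < \ell$.}
For initial points near $x$, let $(w^{(k)},0)$ be the image of $Z$ on flight $k$. It is constant along the flight and depends analytically on the initial point. The flow preserves $\omega$, so $\theta = \ip{w^{(k)}}{\rd v^{(k)}}$.

Let $P$ be the projection for the collision that ends flight $k$. The image of $Z$ has $\eta = 0$ on both sides of this collision. So by Lemma \ref{le:derivative} we have $P w^{(k)} = \alpha P v^{(k)}$, where $\alpha$ is analytic because $P v^{(k)} \ne 0$. Therefore
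\begin{equation}
\theta = \big\langle (I-P) w^{(k)}, \rd \big( (I-P) v^{(k)} \big) \big\rangle
+ \alpha \,\rd \big( \tfrac{1}{2} \| P v^{(k)} \|^2 \big).
\nonumber
\end{equation}
This has the form $\theta = \sum_j g_j \,\rd G_j$, where the $G_j$ are $\frac{1}{2} \| P v^{(k)} \|^2$ and the coordinates of $(I-P) v^{(k)}$. Each $\rd G_j$ vanishes on $H_k$. By \eqref{eq:conservation} each $G_j$ is also a function of $v^{(k+1)}$, so $\rd G_j$ vanishes on $H_{k+1}$. Thus $\rd \theta = \sum_j \rd g_j \wedge \rd G_j$ is zero on any two vectors of $H_k + H_{k+1}$.

\myStep{2}{Representation of $\rd \theta$ by an operator.}
The rest of the proof takes place at $x$. The form $\omega$ is non-degenerate on $\cN^\omega / \cN$, which has dimension $2(D - \dim W)$. We have $\cN \subset H_k \subset \cN^\omega$, so each $h_k = H_k / \cN$ is a Lagrangian subspace, that is, it equals its own skew-orthogonal complement. Since $x$ is $\ell$-settled, \eqref{eq:twoEnds} shows that any two of $h_{-\ell}$, $h_0$, and $h_\ell$ are complementary.

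In particular $\cN^\omega = H_0 + H_\ell$. By Step 1, $\rd \theta$ vanishes on $H_0$ and on $H_\ell$, and both spaces contain $\cN$. Hence $\rd \theta(\cN,\cN^\omega) = 0$, so $\rd \theta$ descends to $\cN^\omega / \cN$. Define an operator $A$ on this quotient by
\begin{equation}
\rd \theta(Y,Y') = \omega(A Y, Y').
\nonumber
\end{equation}
As both forms are skew-symmetric,
\begin{equation}
\omega(A Y, Y') = \omega(Y, A Y').
\label{eq:adjoint}
\end{equation}
We must show $A = 0$.

\myStep{3}{The operator is nilpotent on $h_0$.}
Since the $h_k$ are Lagrangian, Step 1 gives $A h_k \subset h_k$ for $|k| \le \ell$, and $A h_k \subset h_{k+1}$ for $-\ell \le k < \ell$. Therefore $A^\ell h_0 \subset h_0 \cap h_\ell = \{ 0 \}$.

\myStep{4}{The operator is symmetric on $h_0$.}
Write each $Y \in h_0$ as $Y = Y_{\rm p} + Y_{\rm f}$, with $Y_{\rm p} \in h_{-\ell}$ and $Y_{\rm f} \in h_\ell$, and define
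\begin{equation}
b(Y,Y') = \omega(Y_{\rm f}, Y'_{\rm p}), \qquad Y, Y' \in h_0 \,.
\nonumber
\end{equation}
Then $0 = \omega(Y,Y') = b(Y,Y') - b(Y',Y)$, so $b$ is symmetric.

The velocity component of $Y$ is zero, so $Y_{\rm p}$ and $Y_{\rm f}$ have representatives $(\xi_{\rm p},\eta) \in H_{-\ell}$ and $(\xi_{\rm f},-\eta) \in H_\ell$. Thus
\begin{equation}
b(Y,Y) = \ip{\xi_{\rm p}}{\eta} + \ip{\xi_{\rm f}}{\eta}
= Q(\xi_{\rm p},\eta) - Q(\xi_{\rm f},-\eta).
\nonumber
\end{equation}
The first representative has $Q = 0$ on flight $-\ell$, and the second has $Q = 0$ on flight $\ell$. By Lemma \ref{le:monotone}, $Q(\xi_{\rm p},\eta) \ge 0 \ge Q(\xi_{\rm f},-\eta)$. If both are zero, then the representatives belong to $\cN_{-\ell,0} = \cN$ and $\cN_{0,\ell} = \cN$ respectively, so $Y = 0$. Hence $b$ is an inner product on $h_0$.

Since $A$ preserves $h_{-\ell}$ and $h_\ell$, we have $(A Y)_{\rm p} = A Y_{\rm p}$ and $(A Y)_{\rm f} = A Y_{\rm f}$. So \eqref{eq:adjoint} gives $b(A Y, Y') = b(Y, A Y')$.

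\myStep{5}{The operator is zero.}
A nilpotent operator that is symmetric for an inner product vanishes, so $A = 0$ on $h_0$. For $Y \in h_0$ we then have $A Y_{\rm p} + A Y_{\rm f} = 0$, and both terms vanish because $h_{-\ell} \cap h_\ell = \{ 0 \}$. The maps $Y \mapsto Y_{\rm p}$ and $Y \mapsto Y_{\rm f}$ are injective because $h_0$ meets $h_\ell$ and $h_{-\ell}$ trivially, so they are onto $h_{-\ell}$ and $h_\ell$. Thus $A = 0$ on $h_{-\ell} \oplus h_\ell$, which is the whole space.
\end{proof}

\section{Synchronised groups and nonzero Lyapunov exponents}
\label{sec:exponents}

In \S\ref{sub:bracket} we apply Proposition \ref{pr:closed} to rotations of relative velocities. Sim\'anyi and Sz\'asz \cite{SiSz00} introduced the group generated by such rotations in their study of cylindric billiards. We then determine the neutral space in \S\ref{sub:sync}, and prove Theorem \ref{th:main} and Proposition \ref{pr:converse} in \S\ref{sub:proof} and \S\ref{sub:converse}.

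\subsection{Two pairs with a common particle}
\label{sub:bracket}

\begin{lemma}
For almost every $x = (q,v)$ the velocities $v_1,\ldots,v_N$ are distinct and the following holds for all distinct $i$, $j$, and $l$. Suppose that for every $w \in W(x)$ there exist $\alpha(w), \alpha'(w) \in \R$ with
\begin{equation}
w_i - w_j = \alpha(w) (v_i - v_j), \qquad
w_i - w_l = \alpha'(w) (v_i - v_l).
\label{eq:twoPairs}
\end{equation}
Then $\alpha(w) = \alpha'(w)$ for every $w \in W(x)$.
\label{le:bracket}
\end{lemma}

\begin{proof}
The first claim is clear. Fix $i$, $j$, $l$, and a nonzero skew-symmetric $d \times d$ matrix $J_0$. Let $J_0$ act on $V$ through each component and put $J = J_0 P_{ij}$ and $J' = J_0 P_{il}$. These maps are skew-symmetric because $J_0$ commutes with the projections. By \eqref{eq:P},
\begin{equation}
\ip{J v}{J' v} = \frac{m_{ij} m_{il}}{m_i} \, J_0 (v_i - v_j) \cdot J_0 (v_i - v_l).
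\nonumber
\end{equation}
This is a nonzero quadratic form on $V$, so it is nonzero at almost every $x$. Also \eqref{eq:twoPairs} implies $J w = \alpha J v$ and $J' w = \alpha' J' v$, and so by skew-symmetry
\begin{equation}
\ip{w}{J v} = \ip{w}{J' v} = 0.
\label{eq:orthogonal}
\end{equation}

For each $\ell$, cover the $\ell$-settled points by countably many connected open sets $O$ over which $\cN_{-\ell,\ell}$ is a trivial analytic bundle. Let $S \subset O$ consist of the $\ell$-settled points at which the hypothesis of the lemma holds. By Lemma \ref{le:settled} it suffices to prove the conclusion at almost every point of $S$, so we may assume $\mu_E(S) > 0$.

Let $Z = (w,0)$ be any analytic section over $O$. The two functions in \eqref{eq:orthogonal} are analytic on $O$ and vanish on $S$, so they vanish throughout $O$. That is, the vector fields $Y = (0,J v)$ and $Y' = (0,J' v)$, which are tangent to $X_E$, satisfy $\theta(Y) = \theta(Y') = 0$ on $O$. At a point of $S$, equation \eqref{eq:orthogonal} holds for all vectors in $W$, so $Y, Y' \in \cN^\omega$. Proposition \ref{pr:closed} and the formula $\rd \theta(Y,Y') = Y \theta(Y') - Y' \theta(Y) - \theta([Y,Y'])$ now give
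\begin{equation}
0 = \ip{w}{(J J' - J' J) v}
= -\ip{J w}{J' v} + \ip{J' w}{J v}
= (\alpha' - \alpha) \ip{J v}{J' v}.
\nonumber
\end{equation}
Every vector of $\cN$ at this point is the value of some section $Z$. So the conclusion holds at every point of $S$ where $\ip{J v}{J' v} \ne 0$.
\end{proof}

\subsection{The neutral space is the flow direction}
\label{sub:sync}

Both $v$ and $W$ are constant along a flight. At a collision with projection $P$, Lemma \ref{le:derivative} shows that each $w \in W$ has an advance, and is mapped into the next space $W$ by \eqref{eq:advance}. This map is onto.

\begin{definition}
A set $C \subset \{ 1,\ldots,N \}$ is {\em synchronised} on a flight if for every $w \in W$ there exists $\alpha \in \R$ such that $w_i - \alpha v_i$ is the same for all $i \in C$.
\end{definition}

\begin{proposition}
For almost every $x \in X_E$ we have $\cN = \R F$.
\label{pr:sufficient}
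\end{proposition}

\begin{proof}
Almost every orbit satisfies Lemma \ref{le:avoid} for all $C$, and satisfies Lemma \ref{le:bracket} at all rational times, hence on every flight. Fix such an orbit. Suppose a nonempty set $C$ is synchronised on some flight, and that the flight ends with a collision of particles $i$ and $l$.

If neither particle is in $C$, the collision does not change the components of $v$ or $w$ indexed by $C$. So $C$ is synchronised on the next flight.

Now suppose $i \in C$. Let $w \in W$ and let $\alpha'$ be its advance, so $w_i - w_l = \alpha' (v_i - v_l)$. We claim that $w_j - \alpha' v_j$ is the same for all $j \in C \cup \{ l \}$. This is immediate if $C = \{ i \}$. Otherwise let $\alpha$ be the number provided by the synchronisation of $C$. If $l \in C$ then $\alpha = \alpha'$ because $v_i \ne v_l$. If $l \notin C$, choose $j \in C \setminus \{ i \}$. Then \eqref{eq:twoPairs} holds for all vectors in $W$, so $\alpha = \alpha'$ by Lemma \ref{le:bracket}. This proves the claim. By \eqref{eq:advance} the collision does not change $w - \alpha' v$, so $C \cup \{ l \}$ is synchronised on the next flight.

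The set $\{ 1 \}$ is synchronised on flight $0$. By the above it remains synchronised, and grows whenever one of its members collides with an outside particle. By Lemma \ref{le:avoid}, eventually all the particles are synchronised. Then for each $w \in W$ some $w - \alpha v \in V$ has equal components, so is zero. Hence $\dim \cN = 1$.
\end{proof}

\subsection{Expansion over blocks of collisions}
\label{sub:proof}

The passage from Proposition \ref{pr:sufficient} to nonzero exponents is the standard cone argument \cite{Wo85,Ma88,LiWo95}. We include it because it is short.

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{le:settled} and Proposition \ref{pr:sufficient}, almost every point has $\cN_{0,\ell} = \R F$ for some $\ell$. So by Lemma \ref{le:monotone}, for almost every $x \in \Sigma$ there exist an integer $k \ge 1$ and a rational $c > 0$ such that
\begin{equation}
Q \big( \rD f^k Y \big) - Q(Y) \ge c \| Y \|^2, \qquad \text{for all } Y \in \hat{\cT}_x \,.
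\label{eq:strict}
\end{equation}
Let $S_{k,c}$ be the set where \eqref{eq:strict} holds. By Birkhoff's theorem almost every $x \in S_{k,c}$ returns to $S_{k,c}$ with positive frequency in both directions of time. By keeping every $k^{\rm th}$ return we obtain a positive frequency of disjoint blocks on which \eqref{eq:strict} applies.

Let $Y \in \hat{\cT}_x$ be nonzero and note that $|Q(Y)| \le \| Y \|^2$. If $Q(Y) \ge 0$, then $Q$ is positive after the first block, is multiplied by at least $1 + c$ over each later block, and does not decrease between blocks. So $Y$ grows exponentially in forward time. If $Q(Y) \le 0$, the same reasoning applies to $-Q$ and shows that $Y$ grows exponentially in backward time. Hence the Oseledets splitting has no subspace with exponent zero. Moreover $Q$ is negative definite on the stable subspace and positive definite on the unstable subspace, so both have dimension $D-1$.

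The time averages of $\tau$ are positive and finite, and free motions of bounded duration change norms by bounded factors. So the same conclusions hold for the flow, which is therefore completely hyperbolic.

By Proposition \ref{pr:KS}, up to a null set $\Sigma$ is a finite or countable union of ergodic components of $f$ of positive measure, each with positive entropy. Their suspensions are the ergodic components of the flow, and these have positive entropy by Abramov's formula.
\end{proof}

\subsection{Attractive steps}
\label{sub:converse}

\begin{proof}[Proof of Proposition \ref{pr:converse}]
With $N = 2$ the walls in $\bT$ are disjoint concentric spheres $\| q \| = R_k$. Put $R_0 = 0$ and choose $k$ with $u_k < 0$. The potential is finite in the shell $R_{k-1} < \| q \| < R_k$, and we take any $E$ above its value there. Let $\psi = \| q \|^2 - \ip{q}{v}^2 / \| v \|^2$ be the squared distance from the centre to the line of motion. Consider the states in the shell with
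\begin{equation}
\psi > R_{k-1}^2 \,, \qquad \| v \|^2 \left( 1 - \psi / R_k^2 \right) < 2 |u_k|.
\nonumber
\end{equation}
They form a nonempty open subset of $X_E$. Their orbits miss the inner wall and are reflected at the outer wall, and reflection preserves $\psi$. So the set is invariant and $\psi$ is a first integral on it. Thus $\rd \psi$ is a bounded invariant linear functional on the spaces $\hat{\cT}_x$, and it vanishes on any vector that decays in either direction of time. But $\rd \psi(q,0) = 2 \psi > 0$, so such vectors do not span $\hat{\cT}_x$.
\end{proof}

\section{A lower bound on the entropy}
\label{sec:entropy}

In \S\ref{sub:fresh} we bound the entropy by a sum over pairs that have recently collided. This adapts the classical relation between the entropy of a billiard and the curvature of wave fronts, see \cite{Wo88,Ch97}. In \S\ref{sub:gibbs} we estimate this sum in the Gibbs ensemble.

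\subsection{The contribution of recent collisions}
\label{sub:fresh}

\begin{definition}
A pair of particles is {\em fresh} at $x$ if the most recent collision of each was with the other. The time since this collision is the {\em age} of the pair.
\end{definition}

Distinct fresh pairs are disjoint. Define
\begin{equation}
g(x) = \sum_{\text{fresh pairs}} \frac{\kappa}{1 + s \kappa},
\nonumber
\end{equation}
where $s$ is the age of the pair and $\kappa$ is the value of $\Delta/R$ at its collision.

\begin{proposition}
For every admissible $E$ we have $h(\Phi^1,\mu_E) \ge \int g \,\rd \mu_E$.
\label{pr:entropy}
\end{proposition}

\begin{proof}
Start at a typical $x \in \Sigma$ with the subspace $V \times \{ 0 \}$. At time $t$ the vector $(\xi,0)$ has become $(\Psi_t \xi, B_t \Psi_t \xi)$, where $\Psi_t$ is invertible and $B_t$ is symmetric and positive semi-definite. Indeed, a free motion of duration $s$ and a collision act respectively by
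\begin{align}
(\Psi,B) &\mapsto \big( (I + s B) \Psi,\, B (I + s B)^{-1} \big), \label{eq:freeB} \\
(\Psi,B) &\mapsto \big( M \Psi,\, M^{-1} B M^{-1} + K \big). \label{eq:collB}
\end{align}
It follows that
\begin{equation}
\ln |\det \Psi_t| = \int_0^t {\rm tr}\, B_{t'} \,\rd t' + \sum_{\rm collisions} \ln |a^+/a^-|.
\label{eq:det}
\end{equation}

We claim that $B_t \ge \sum K (I + s K)^{-1}$, where the sum is over the pairs that are fresh at time $t$ and have collided since the start. The terms act on mutually orthogonal subspaces, because $K = P K P$ and the pairs are disjoint. The map $B \mapsto B (I + s B)^{-1} = \frac{1}{s} \big( I - (I + s B)^{-1} \big)$ preserves order, so the claim persists under \eqref{eq:freeB}. At a collision of $i$ and $j$, first discard the terms that involve $i$ or $j$. The remaining terms annihilate $n$, so are unchanged when multiplied on either side by $M^{-1}$. Then \eqref{eq:collB} supplies the term of the new fresh pair. This proves the claim. By Lemmas \ref{le:derivative} and \ref{le:avoid} we conclude that ${\rm tr}\, B_t \ge g(\Phi^t(x))$ for all large $t$.

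The map $\Psi_t$ sends the initial velocity to the velocity at time $t$. So the map it induces between the quotients by these vectors has determinant $|\det \Psi_t|$, up to a bounded factor. This induced map is obtained by restricting the derivative of the flow to a $(D-1)$-dimensional subspace of $\hat{\cT}_x$ and projecting onto the position component. Hence the growth rate of \eqref{eq:det}, per iterate of $f$, is at most the sum $\lambda(x)$ of the positive Lyapunov exponents of $f$. By Birkhoff's theorem,
\begin{equation}
\int \lambda \,\rd \nu \ge \int \tau \,\rd \nu \int g \,\rd \mu_E + \int \ln |a^+/a^-| \,\rd \nu.
\nonumber
\end{equation}
The last integral is zero, since the time reversal $(q,v^-) \mapsto (q,-v^+)$ preserves $\nu$ and exchanges $|a^-|$ and $|a^+|$. The left side is $h(f,\nu)$ by Proposition \ref{pr:KS}, and $h(f,\nu) = h(\Phi^1,\mu_E) \int \tau \,\rd \nu$ by Abramov's formula.
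\end{proof}

\subsection{Fresh pairs in the Gibbs ensemble}
\label{sub:gibbs}

\begin{proof}[Proof of Theorem \ref{th:entropy}]
The conditional measures of $\mu_\beta$ on the energy surfaces are the $\mu_E$, and entropy is the integral of the entropies of these measures. So by Proposition \ref{pr:entropy} it suffices to show $\int g \,\rd \mu_\beta \ge c N$. We restore a uniformly distributed common translation, so that the particles have positions in $\R^d/\Gamma$. Let $r = r_p$ be the range of $\varphi$ and put $r^* = 2 r + 4$. Below, $c_0, c_1, \ldots$ are positive constants that depend only on $d$, $\varphi$, $\rho$, and $\beta$, and $L$ is assumed to be large.

\myStep{1}{The probability of an empty ball.}
Let $\Lambda$ be the complement in $\R^d/\Gamma$ of a ball of radius $r^*$, and let $b$ be the volume of this ball. Let $z_k$ and $z_k(\Lambda)$ be the integrals of $\re^{-\beta U}$ over the positions of $k$ particles in the torus and in $\Lambda$, respectively. Put $\bar{\varphi} = \int_{\R^d} \varphi(|y|) \,\rd y$. Jensen's inequality for the last particle gives, for $k \le N$,
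\begin{equation}
z_{k+1}(\Lambda) \ge z_k(\Lambda) \,|\Lambda| \,\re^{-\beta k \bar{\varphi} / |\Lambda|}
\ge z_k(\Lambda) L^d / c_0 \,,
\nonumber
\end{equation}
where $c_0 = 2 \re^{2 \beta \rho \bar{\varphi}}$ and we used $|\Lambda| \ge L^d/2$. Now sum over the number $j$ of particles in the ball, and drop their interactions by using $\varphi \ge 0$. This gives
\begin{equation}
z_k \le \sum_{j=0}^k \binom{k}{j} b^j z_{k-j}(\Lambda)
\le \left( 1 + c_0 b L^{-d} \right)^k z_k(\Lambda)
\le \re^{c_0 b \rho} z_k(\Lambda).
\label{eq:hole}
\end{equation}

\myStep{2}{There are many isolated pairs.}
Let $0 < \ee < 1$. Call a pair $i < j$ {\em isolated} if all other particles are further than $r^*$ from $q_i$, both $|v_i| \le 1$ and $|v_j| \le 1$, and
\begin{equation}
q_i - q_j = r e + s (v_i - v_j), \qquad
\text{with } |e| = 1,~ e \cdot (v_i - v_j) \ge 1,~ 0 < s < \ee.
\label{eq:isolated}
\end{equation}
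The velocities are independent of the positions, and $(v_i,v_j)$ is Gaussian with covariance tending to $\beta^{-1} I$ as $N \to \infty$. The volume element of $q_i - q_j$ in \eqref{eq:isolated} is $r^{d-1} \,e \cdot (v_i - v_j) \,\rd e \,\rd s$. So the allowed values of $q_i - q_j$ have expected volume at least $c_1 \ee$. The members of an isolated pair contribute nothing to $U$. Therefore a given pair is isolated with probability at least
\begin{equation}
\frac{c_1 \ee L^d z_{N-2}(\Lambda)}{z_N} \ge c_1 \ee L^{-d} \re^{-c_0 b \rho},
\nonumber
\end{equation}
by \eqref{eq:hole} and $z_N \le L^{2d} z_{N-2}$. The expected number of isolated pairs is thus at least $c_2 \ee N$.

\myStep{3}{Few isolated pairs are disturbed.}
Call an isolated pair {\em disturbed} if a third particle $l$ comes within distance $r$ of one of its members during $[-s,0]$, with $s$ as in \eqref{eq:isolated}. Follow the orbit backwards to the first such encounter. Until then $i$ and $j$ move freely, so each travels a distance less than $1$. At time $0$ particle $l$ is further than $r + 2$ from both. So the length $\delta_l$ of its path during $[-\ee,0]$ is at least $1$. Also $q_i$ is within distance $\delta_l + 2 r + 3$ of $q_l$ at time $0$.

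The points $q_i$ of distinct isolated pairs are more than $r^*$ apart. So particle $l$ is the first to disturb at most $c_3 \delta_l^d$ pairs. By Jensen's inequality and the invariance of $\mu_\beta$,
\begin{equation}
\int \delta_l^d \,\rd \mu_\beta \le \ee^d \int |v_l|^d \,\rd \mu_\beta \,.
\nonumber
\end{equation}
Hence the expected number of disturbed pairs is at most $c_4 \ee^d N$.

\myStep{4}{Conclusion.}
An undisturbed isolated pair is fresh, has age less than $1$, and at its collision $\frac{1}{\sqrt{2}} \le a^+ \le \sqrt{2}$. Either this collision was a reflection, with $\Delta = 2 a^+$, or the pair left the outermost step, with $\Delta = 2 u_p / (a^+ + a^-) \ge u_p / a^+$. In both cases the pair contributes at least some $c_5$ to $g$. Thus
\begin{equation}
\int g \,\rd \mu_\beta \ge c_5 \left( c_2 \ee - c_4 \ee^d \right) N.
\nonumber
\end{equation}
Since $d \ge 2$, the coefficient of $N$ is positive for a small value of $\ee$ that does not depend on $N$.
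\end{proof}

\section{Discussion}
\label{sec:conc}

We have shown that the complete hyperbolicity of the hard-sphere gas does not depend on the spheres being hard. It holds for every repulsive step potential, however low the steps are compared with the energy and however many particles overlap. Repulsion enters only through the sign \eqref{eq:Delta}. The integrability condition of \S\ref{sec:neutral} uses this sign and the conservation laws \eqref{eq:conservation}, and needs no bound on the growth of neutral vectors.

The main open question is ergodicity. Theorem \ref{th:main} allows countably many ergodic components, and one expects only one when the accessible part of $\bT$ is connected. The local ergodic theorems of \cite{SiCh87,LiWo95,DeMa13} rely on a uniform bound on the contraction of unstable vectors. For hard spheres this comes from $M$ being an isometry. On entering a step, however, $M$ contracts the normal direction by the factor $a^+/a^-$, which can be arbitrarily small, so a new estimate appears to be needed.

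Every continuous, non-increasing potential of finite range is a uniform limit of repulsive step potentials. Uniform convergence gives no control of the derivative of the flow, so our results do not decide hyperbolicity for the limit. It would also be of interest to treat containers with walls, where the Galilean argument of Lemma \ref{le:avoid} is not available.

\appendix
\section{The Katok--Strelcyn conditions}
\label{app:KS}

We use the following results of Katok and Strelcyn \cite{KaSt86} (Part II, \S13, and Parts III and IV). Let $\cZ$ be a closed subset of a compact Riemannian manifold, possibly with corners, that contains the boundary. Let $f$ be a $C^2$ diffeomorphism from the complement of $\cZ$ onto its image, preserving an absolutely continuous probability measure $\nu$. Suppose there exist $C, a, b > 0$ such that
\begin{enumerate}
\item[(i)] the $\ee$-neighbourhood of $\cZ$ has $\nu$-measure at most $C \ee^a$, for all $\ee > 0$;
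\item[(ii)] the first and second derivatives of $f$ and $f^{-1}$ at $x$ have norm at most $C \,{\rm dist}(x,\cZ)^{-b}$.
\end{enumerate}
Then Pesin's formula holds: $h(f,\nu)$ is the integral of the sum of the positive Lyapunov exponents. If also all exponents are nonzero almost everywhere, then up to a null set the manifold is a finite or countable union of ergodic components of positive measure.

\begin{proposition}
These conclusions hold for the return map of \S\ref{sub:return}, with exponents computed on the spaces $\hat{\cT}_x$. Pesin's formula also holds on each invariant set of positive measure.
\label{pr:KS}
\end{proposition}

\begin{proof}
In a fundamental parallelepiped the walls are finitely many pieces of quadrics and hyperplanes, and there are finitely many possible speeds. Divide $\Sigma$ according to the wall, the speed, and the index and sign of the largest coordinate, in absolute value, of each of $n$ and $v^-$. Discard a set of lower dimension. On each piece, deleting these two coordinates from $(q,v^-)$ gives a semi-algebraic chart with bounded derivative and bounded inverse derivative. Place the images of the charts disjointly in a cube in $\R^{2D-2}$. On the rest of the cube let $f$ be the identity and $\nu$ be zero. The measure $\nu$ then has bounded density.

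The next event along an orbit is defined by a first-order formula in polynomial equations and inequalities. So $f$ and $f^{-1}$ are semi-algebraic by the Tarski--Seidenberg theorem. They are therefore analytic outside a closed semi-algebraic set $\cZ$ of lower dimension, which we take to include the boundaries of the pieces and of the cube. Their derivatives are semi-algebraic and continuous off $\cZ$, so (ii) follows from the \L ojasiewicz inequality \cite[\S2.6]{BoCo98}. The set $\cZ$ is bounded and lies in an algebraic hypersurface, so its $\ee$-neighbourhood has volume $O(\ee)$ \cite{Wo93}. This gives (i), both for $\nu$ and for its normalised restriction to any invariant set of positive measure.

Finally, the natural isomorphism from the tangent space of $\Sigma$ to $\hat{\cT}_x$ and its inverse have norms at most a constant times $1/|a^-|$. As $\ln |a^-|$ is $\nu$-integrable, the two spaces give the same Lyapunov exponents.
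\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Ba88}
P.R.~Baldwin. Soft billiard systems. {\em Phys. D}, 29:321--342, 1988.

\bibitem{BaTo06}
P.~B\'alint and I.P.~T\'oth. Hyperbolicity in multi-dimensional Hamiltonian systems with applications to soft billiards. {\em Discrete Contin. Dyn. Syst.}, 15:37--59, 2006.

\bibitem{BoCo98}
J.~Bochnak, M.~Coste, and M.-F.~Roy. {\em Real Algebraic Geometry.} Springer, 1998.

\bibitem{Ch97}
N.~Chernov. Entropy, Lyapunov exponents, and mean free path for billiards. {\em J. Stat. Phys.}, 88:1--29, 1997.

\bibitem{ChCo22}
T.~Chumley, M.~Covey, C.~Cox, and R.~Feres. Chaotic lensed billiards. arXiv:2211.14199, 2022.

\bibitem{DeMa13}
G.~Del Magno and R.~Markarian. A local ergodic theorem for non-uniformly hyperbolic symplectic maps with singularities. arXiv:1010.1229, 2010.

\bibitem{Do99}
V.J.~Donnay. Non-ergodicity of two particles interacting via a smooth potential. {\em J. Stat. Phys.}, 96:1021--1048, 1999.

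\bibitem{DoLi91}
V.~Donnay and C.~Liverani. Potentials on the two-torus for which the Hamiltonian flow is ergodic. {\em Commun. Math. Phys.}, 135:267--302, 1991.

\bibitem{KaSt86}
A.~Katok and J.-M.~Strelcyn, with F.~Ledrappier and F.~Przytycki. {\em Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities.} Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{KrSi90}
A.~Kr\'amli, N.~Sim\'anyi, and D.~Sz\'asz. A ``transversal'' fundamental theorem for semi-dispersing billiards. {\em Commun. Math. Phys.}, 129:535--560, 1990.

\bibitem{Ku76}
I.~Kubo. Perturbed billiard systems, I. {\em Nagoya Math. J.}, 61:1--57, 1976.

\bibitem{LiWa98}
C.N.~Likos, M.~Watzlawek, and H.~L\"owen. Freezing and clustering transitions for penetrable spheres. {\em Phys. Rev. E}, 58:3135--3144, 1998.

\bibitem{LiWo95}
C.~Liverani and M.P.~Wojtkowski. Ergodicity in Hamiltonian systems. {\em Dynamics Reported (N.S.)}, 4:130--202, 1995.

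\bibitem{Ma88}
R.~Markarian. Billiards with Pesin region of measure one. {\em Commun. Math. Phys.}, 118:87--97, 1988.

\bibitem{Ma92}
R.~Markarian. Ergodic properties of plane billiards with symmetric potentials. {\em Commun. Math. Phys.}, 145:435--446, 1992.

\bibitem{RoTu22}
V.~Rom-Kedar and D.~Turaev. Stable motions of high energy particles interacting via a repelling potential. arXiv:2208.14993, 2022.

\bibitem{Si02}
N.~Sim\'anyi. The complete hyperbolicity of cylindric billiards. {\em Ergodic Theory Dynam. Systems}, 22:281--302, 2002.

\bibitem{Si13}
N.~Sim\'anyi. Singularities and non-hyperbolic manifolds do not coincide. {\em Nonlinearity}, 26:1703--1717, 2013.

\bibitem{SiSz99}
N.~Sim\'anyi and D.~Sz\'asz. Hard ball systems are completely hyperbolic. {\em Ann. of Math.}, 149:35--96, 1999.

\bibitem{SiSz00}
N.~Sim\'anyi and D.~Sz\'asz. Non-integrability of cylindric billiards and transitive Lie group actions. {\em Ergodic Theory Dynam. Systems}, 20:593--610, 2000.

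\bibitem{Si70}
Ya.G.~Sinai. Dynamical systems with elastic reflections. {\em Russian Math. Surveys}, 25(2):137--189, 1970.

\bibitem{SiCh87}
Ya.G.~Sinai and N.I.~Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. {\em Russian Math. Surveys}, 42(3):181--207, 1987.

\bibitem{Sz00}
D.~Sz\'asz. Ball-avoiding theorems. {\em Ergodic Theory Dynam. Systems}, 20:1821--1849, 2000.

\bibitem{Wo85}
M.~Wojtkowski. Invariant families of cones and Lyapunov exponents. {\em Ergodic Theory Dynam. Systems}, 5:145--161, 1985.

\bibitem{Wo88}
M.P.~Wojtkowski. Measure theoretic entropy of the system of hard spheres. {\em Ergodic Theory Dynam. Systems}, 8:133--153, 1988.

\bibitem{Wo98}
M.P.~Wojtkowski. Hamiltonian systems with linear potential and elastic constraints. {\em Fund. Math.}, 157:305--341, 1998.

\bibitem{Wo93}
R.~Wongkew. Volumes of tubular neighbourhoods of real algebraic varieties. {\em Pacific J. Math.}, 159:177--184, 1993.

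\end{thebibliography}
}

\end{document}
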